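\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newcommand\bZ{\mathbb{Z}}
\newcommand\bQ{\mathbb{Q}}
\newcommand\SL{\operatorname{SL}}
\newcommand\mb[1]{\overset{#1}{\twoheadrightarrow}}
\newcommand\ma[1]{\overset{#1}{\to}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\newtheorem{claim}{Claim}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Short relations between two rational parabolics]{Short relations in groups generated by two parabolic elements with rational parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{M\"obius groups, relation numbers, syllable length, unit fractions}
\subjclass[2020]{Primary: 20E05, 20H10; Secondary: 30F35, 11D68}

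\begin{abstract}
For a rational number $q=s/r$ with $s>0$, let $G_q$ be the group generated by
\[a=\begin{pmatrix}1&0\\1&1\end{pmatrix},\quad b_q=\begin{pmatrix}1&q\\0&1\end{pmatrix}.\]
We bound the length of the shortest relation in $G_q$ in terms of the numerator alone. Whenever $|q|<4$, there is a relation with $e^{O(\sqrt s)}$ syllables. For all but finitely many $r$, there is one with $O(\sqrt s\log 2s)$ syllables. Kim and Koberda obtained bounds independent of $r$ for $s\le27$, $s\ne24$, where they showed that $s/r$ is a $2$--step relation number for all large $r$. We extend that statement to all $s\le35$, prove it for every $s$ and almost all $r$, and show that its validity for every $s$ is equivalent to Schinzel's conjecture on sums of three signed unit fractions.
\end{abstract}

\maketitle

\section{Introduction}
Given a nonzero rational number $q$, consider the matrices
\[a=\begin{pmatrix}1&0\\1&1\end{pmatrix},\quad b_q=\begin{pmatrix}1&q\\0&1\end{pmatrix}\]
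and the group $G_q=\langle a,b_q\rangle\le\SL_2(\bQ)$. By Sanov~\cite{Sanov} and Brenner~\cite{Brenner}, these matrices satisfy no relation when $|q|\ge4$. Lyndon and Ullman~\cite{LU} asked whether they always satisfy one when $|q|<4$, and a positive answer is the Main Conjecture of Kim and Koberda~\cite{KK}. This paper concerns how short such a relation can be.

\begin{defn}[see \cite{KK}]
Let $F=\langle x,y\rangle$ be free of rank two. We call $q$ an \emph{$\ell$--step relation number} if $w(a,b_q)$ is lower triangular for some word
\[w=y^{m_1}x^{m_2}\cdots y^{m_{2k+1}}\in F\]
with $0\le k\le\ell$ and all $m_i\ne0$. We write $\ell(q)$ for the least such $\ell$, and $\ell(q)=\infty$ if there is none.
\end{defn}

The shortest relation between $a$ and $b_q$ has at least $2\ell(q)$ and at most $8(\ell(q)+1)$ syllables; see Lemma~\ref{l:basic} and \cite[Remark 2.2]{KK}. For a positive integer $s$, put
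\[
L(s):=\sup\{\ell(s/r)\mid r\in\bZ,\ |r|>s/4\},\qquad
E_s:=\{r\ge1\mid \ell(s/r)>2\}.
\]
The main theorem of Kim and Koberda \cite[Theorem 1.4]{KK} says that $L(s)$ and $E_s$ are both finite when $s\le27$ and $s\ne24$, and that $E_{24}$ has density zero.

\subsection{Main results}
Our first result bounds $L(s)$ for every $s$, and gives a much smaller bound outside a finite set of denominators.

\begin{thm}\label{t:main}
There is an absolute constant $C$ such that the following hold for all integers $s\ge1$ and $r\ne0$.
\begin{enumerate}
\item\label{p:large} If $|r|\ge(2s)^{C\sqrt s}$, then $\ell(s/r)\le C\sqrt s\,\log 2s$.
\item\label{p:all} If $|s/r|<4$, then $\ell(s/r)\le e^{C\sqrt s}$.
\end{enumerate}
\end{thm}

The proof is elementary, and $C$ is effective. Part~(\ref{p:all}) contains the Main Conjecture of~\cite{KK}. The point of the theorem is the uniformity in $r$, which does not follow from non-freeness of each individual group. Some dependence on $s$ is necessary in part~(\ref{p:all}): together with Proposition~\ref{p:lower}, it gives
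\[\tfrac12\sqrt s-1< L(s)\le e^{C\sqrt s}.\]

One would like to replace the bound in part~(\ref{p:large}) by $2$. Our second result identifies what this requires. Call a rational number a \emph{three--term fraction} if it equals $1/z_1+1/z_2+1/z_3$ for some nonzero integers $z_i$ of arbitrary signs. \emph{Schinzel's conjecture}, a relative of the Erd\H os--Straus conjecture, asserts that for each $s$, the number $s/r$ is a three--term fraction for all sufficiently large $r$; see \cite[D11]{Guy}.

\begin{thm}\label{t:two}
The following hold.
\begin{enumerate}
\item\label{p:35} The set $E_s$ is finite for every $s\le35$, including $s=24$.
\item\label{p:density} For every $s$, there is $c_s>0$ such that
\[\#(E_s\cap[1,N])=O_s\left(N\exp\left(-c_s(\log N)^{2/3}\right)\right).\]
\item\label{p:equiv} The sets $E_s$ are finite for all $s$ if and only if Schinzel's conjecture is true.
\end{enumerate}
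\end{thm}

Part~(\ref{p:density}) answers \cite[Question 1.6]{KK}, which asks whether $E_s$ always has density zero.

We do not prove Schinzel's conjecture, nor that some absolute constant can replace the bound in Theorem~\ref{t:main}~(\ref{p:large}). We also leave open the true growth of $L(s)$.

\begin{que}
Is $L(s)$ bounded by a polynomial in $s$?
\end{que}

\subsection{Notes and references}
Non-freeness for $s\le16$ is due to Farbman~\cite{Farbman}. Since~\cite{KK}, new sequences of rational relation numbers have been found in \cite{Smilga,BTWZZ,JY}, and certain groups $G_{s/r}$ have been shown to have finite index in $\SL_2(\bZ[1/r])$ \cite{DFH,NB}. Brody, Fisher, Mj and van Limbeek~\cite{BFMvL} derived non-freeness for all rational $0<|q|<4$ from the Greenberg--Shalom hypothesis. The introduction of~\cite{JY} surveys the recent literature.

It is known that $\ell(q)\to\infty$ as $q\to4$ \cite{Gutan}, and Yaari~\cite{Yaari} proved a lower bound of order $(4-q)^{-1/2}$. Proposition~\ref{p:lower} is a version of that bound, included for comparison.

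We use two results on unit fractions, and only for Theorem~\ref{t:two}. Stewart and Webb~\cite{SW} proved Schinzel's conjecture for each $s\le35$; see also \cite[D11]{Guy}. Vaughan~\cite{Vaughan} proved that for each $s$ there is $c>0$ such that $s/r$ is a sum of three positive unit fractions for all but $O_s(N\exp(-c(\log N)^{2/3}))$ integers $r\le N$; see also~\cite{PW}.

Several ingredients of the proofs are familiar. Finding relations from orbits of vectors, and shortening vectors by a Euclidean algorithm, go back to \cite{LU,TT,KK}. Lemma~\ref{l:words} is a quantitative form of Beardon's theorem~\cite{Beardon} that a nonelementary Fuchsian group with a parabolic element has critical exponent greater than $1/2$. Lemma~\ref{l:graph} is a variant of the Moore bound for the girth of a graph. The divisibility argument in Lemma~\ref{l:unit} is the one behind the usual parametrization of Erd\H os--Straus solutions~\cite{ET}.

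\subsection{General strategy and intuition}
The group $G_{s/r}$ contains the integral group $G_s=\langle a,b_q^r\rangle$, which has at least about $R^{1+c/\sqrt s}$ elements of norm at most $R$. Pairs of such elements are therefore more numerous than $R^2$, which is roughly the area of the hyperbolic disc containing the corresponding orbit points. Both parts of Theorem~\ref{t:main} convert this surplus into a relation.

For large $r$, we compare $G_s$ with its conjugate $\langle a^r,b_q\rangle\le G_q$. We build a finite graph from orbits of these two groups, with an edge whenever a power of $b_q$ carries a point of one orbit to a point of another. Edges are counted by solutions of congruences $v'\equiv rv\pmod u$. If the solutions are badly distributed for many primes $u$, then $\ell(q)\le2$. Otherwise the graph has many more edges than vertices, and two short cycles give a relation. The size of the graph does not depend on $r$.

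For the remaining $r$, we count words of a given weight whose matrices have bounded norm. Since $|q|<4$, their number grows at a positive exponential rate. By the Cauchy--Schwarz inequality, the surplus above raises this rate by a factor $1+c/\sqrt s$ each time the weight is tripled. After $O(\sqrt s)$ steps there are more words than available rational matrices.

\section{Notation and terminology}
Throughout, $q=s/r$ with $s\ge1$, and $\rho\colon F\to G_q$ is the homomorphism $w\mapsto w(a,b_q)$. A \emph{syllable} of $w\in F$ is a maximal power of $x$ or of $y$ in its reduced form. Constants are absolute unless indicated otherwise, and $\|\cdot\|$ is the Euclidean operator norm. Matrices act on row vectors from the right. As in~\cite{KK}, we record the actions of $b_q^m$ and $a^m$ by
\[(\xi,\eta)\mb{m}(\xi,\eta+mq\xi),\qquad(\xi,\eta)\ma{m}(\xi+m\eta,\eta).\]
A matrix is lower triangular exactly when it sends $(1,0)$ to a multiple of $(1,0)$.

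\begin{lem}\label{l:basic}
The following hold.
\begin{enumerate}
\item If $w\in F\setminus\langle x\rangle$ has at most $n$ syllables and $\rho(w)$ is lower triangular, then $\ell(q)\le n/2$. This applies to every nontrivial $w\in\ker\rho$.
\item We have $\ell(q/n)\le\ell(q)$ for every nonzero integer $n$.
\item We have $\ell(q)\le2$ for $q\in\{1,2,3\}$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), remove any initial or terminal power of $x$ from $w$; the image stays lower triangular. Part (2) holds since $b_q=b_{q/n}^n$. Part (3) is \cite[Example 2.4]{KK}.
\end{proof}

In particular $\ell(-q)=\ell(q)$, and \emph{we assume from now on that $r>0$.}

\begin{lem}\label{l:divisor}
Let $h,h'$ be integers with $h\ne0$ and $h'\ne rh$. Suppose $rh-h'$ has a divisor $d>1$ that is congruent to $1$ modulo $s|h|\max(1,|h'|)$. Then $\ell(q)\le2$.
\end{lem}
\begin{proof}
We have the moves
\[(1,0)\mb{rh}(1,sh)\ \ma{(d-1)/(sh)}\ (d,sh)\ \mb{(h'-rh)/d}\ (d,qh').\]
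If $h'=0$, we are done. Otherwise we continue with
\[(d,qh')\ \ma{r(1-d)/(sh')}\ (1,qh')\mb{-h'}(1,0).\]
All the exponents are nonzero integers.
\end{proof}

\begin{prop}[cf.\ \cite{Yaari}]\label{p:lower}
If $r=\lfloor s/4\rfloor+1$, then $\ell(s/r)>\frac12\sqrt s-1$.
\end{prop}
\begin{proof}
Suppose $y^{m_1}\cdots y^{m_{2k+1}}$ has lower triangular image. Follow the orbit of $(1,0)$, and list the coordinate changed by each move, dividing second coordinates by $\sqrt q$. This gives numbers with
\[t_{-1}=0,\quad t_0=1,\quad t_i=t_{i-2}+m_i\sqrt q\,t_{i-1},\quad t_{2k+1}=0.\]
Hence $\sqrt q\,|t_i|\le|t_{i-1}|+|t_{i+1}|$ for $0\le i\le2k$. Put $\phi=\pi/(2k+2)$. Multiplying by $\sin((i+1)\phi)$ and summing, we get $\sqrt q\le2\cos\phi$. Therefore
\[(k+1)^{-2}\le\sin^2\phi\le1-q/4<4/s.\qedhere\]
\end{proof}

\section{Two counting lemmata}
Let $P_j\subset F$ be the set of words
\[g=y^{n_1}x^{m_1}\cdots y^{n_j}x^{m_j}\]
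in which all exponents are positive.

\begin{lem}\label{l:words}
Let $j\ge1$, $\tau>0$ and $M\ge2$, with $4(1+\tau)\le e^M$. Suppose that $\nu\colon P_j\to[1,\infty)$ satisfies $\nu(g)\le\prod_i4\tau n_im_i$ whenever all $n_i\ge1/\tau$. Then there exist an integer $R\in[1,e^{3Mj}]$ and a finite set $W\subset P_j$ such that $R\le\nu<2R$ on $W$ and
\[\frac{\#W}{R}\ge\frac1{5Mj}\left(\frac{M^2}{4\tau}\right)^j.\]
\end{lem}
\begin{proof}
Put $n_0=\lceil1/\tau\rceil$, and consider the words with $1\le m_i\le e^M$ and $n_0\le n_i\le n_0e^M$. The reciprocals of the integers in each range sum to at least $M$. So the sum of $1/\nu(g)$ over these words is at least $(M^2/4\tau)^j$. Since $\tau n_0\le1+\tau$, they all satisfy $\nu(g)\le e^{3Mj}$. At most $5Mj$ intervals $[2^i,2^{i+1})$ meet $[1,e^{3Mj}]$, and we take the one that contributes most to the sum.
\end{proof}

Graphs may have multiple edges. A path is \emph{reduced} if it does not backtrack.

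\begin{lem}\label{l:graph}
Let $D,k,V$ be positive integers with $D^k>V$. A finite graph with at most $V$ vertices and at least $(5D+1)V$ edges has two closed paths of length at most $2k$, based at the same vertex, which do not commute in the fundamental group.
\end{lem}
\begin{proof}
Repeatedly deleting vertices of degree at most $5D$ cannot remove all the edges. So there is a subgraph of minimum degree at least $5D+1$. From one of its vertices there start at least $(5D)^k>5^kV$ reduced paths of length $k$. More than $5^k\ge4k+1$ of them, say $\gamma_1,\gamma_2,\ldots$, have the same endpoint. The loops $\gamma_i\gamma_1^{-1}$ are distinct in the fundamental group, which is free. If they commuted pairwise, they would lie in an infinite cyclic group $\langle\gamma\rangle$. But the reduced path representing $\gamma^n$ has length at least $|n|$, so at most $4k+1$ elements of $\langle\gamma\rangle$ have length at most $2k$.
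\end{proof}

\section{Large denominators}
In this section we prove Theorem~\ref{t:main}~(\ref{p:large}). We may assume that $\ell(q)>2$.

\subsection{Choice of parameters}
Put
\[M=4\sqrt s,\qquad j=\lceil\log s\rceil+j_0,\]
where $j_0$ is a large absolute integer. For $g\in P_j$, let $\hat g=g(a^s,b_1)\in\SL_2(\bZ)$. Thus the syllables $y^n$ and $x^m$ of $g$ act by
\begin{equation}\label{e:moves}
(u,v)\mapsto(u,v+nu)\quad\text{and}\quad(u,v)\mapsto(u+smv,v).
\end{equation}
Let $\nu(g)$ be the first coordinate of $(1,1)\hat g$. Then
\[1\le\nu(g)\le\prod_i(1+n_i)(1+sm_i)\le\prod_i4sn_im_i.\]
Lemma~\ref{l:words} with $\tau=s$ gives $R\le e^{3Mj}$ and $W\subset P_j$ with $R\le\nu<2R$ on $W$ and
\[\#W\ge 4^jR/(5Mj).\]
Set $H=96R^2$ and $U=(sH)^{10}$. These choices depend only on $s$, and
\[\log2U=O(Mj)=O(\sqrt s\log2s).\]
So it suffices to prove that $\ell(q)=O(Mj)$ whenever $r>2U$. \emph{We assume $r>2U$ for the rest of this section.}

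\subsection{Roots and good primes}
A \emph{root} is a pair of integers $p=(u_0,v_0)$ with $0<v_0<u_0<2v_0$.

\begin{claim}\label{c:cone}
For each $g\in W$, there is an open interval $I_g\subset(0,1)$ of length at least $12/H$ such that
\[\{p\hat g\mid p\text{ is a root}\}=\{(u,v)\in\bZ^2\mid u>0,\ v/u\in I_g\}.\]
If $(u,v)=(u_0,v_0)\hat g$ for a root $(u_0,v_0)$, then $v_0\le u/R$, and $(u,v)$ determines both $g$ and the root.
\end{claim}
\begin{proof}
The roots are the integer points of the open cone spanned by $(1,1)$ and $(2,1)$. Write $(1,1)\hat g=(A,B)$ and $(2,1)\hat g=(A',B')$. Then $R\le A<2R$, $A'\le2A$ and $A'B-AB'=1$. So we can take $I_g=(B'/A',B/A)$, which has length $1/(AA')\ge1/(8R^2)$. Since $\hat g$ has nonnegative entries, $u\ge v_0A\ge v_0R$.

Now follow a root through the moves \eqref{e:moves}. We have $0<v<u$ before each $y$--syllable and at the end, and $0<u<v$ before each $x$--syllable. Hence $I_g\subset(0,1)$. Moreover, the exponents are recovered from $(u,v)$ in reverse order, by alternately dividing $u$ by $sv$ and $v$ by $u$ with remainder.
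\end{proof}

For a prime $u\in(U,2U]$, consider the lattice
\[\Lambda_u=\{(v,v')\in\bZ^2\mid v'\equiv rv\pmod u\},\]
which has covolume $u$. We call $u$ \emph{good} if every nonzero vector of $\Lambda_u$ has length greater than $H$. A good prime does not divide $r$, since $(1,0)\notin\Lambda_u$.

\begin{claim}\label{c:good}
There are at least $U/(6\log2U)$ good primes. If $u$ is good and $g,g'\in W$, then $uI_g\times uI_{g'}$ contains at least $36u/H^2$ points of $\Lambda_u$.
\end{claim}
\begin{proof}
Let $(h,h')$ be a nonzero vector of length at most $H$ that lies in some $\Lambda_u$. Then $h\ne0$ since $u>H$, and $h'\ne rh$ since $r>H$. Put $n=s|h|\max(1,|h'|)\le sH^2<U$.

Suppose $(h,h')\in\Lambda_u$ for $n$ distinct primes $u_1,\ldots,u_n\in(U,2U]$. These are prime to $n$, and two of the products $u_1\cdots u_i$ with $0\le i\le n$ agree modulo $n$. Their quotient is a divisor $d>1$ of $rh-h'$ with $d\equiv1\pmod n$. By Lemma~\ref{l:divisor}, this contradicts $\ell(q)>2$.

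There are at most $9H^2$ vectors $(h,h')$, so at most $9sH^4\le\sqrt U$ primes fail to be good. By Chebyshev's estimate, $(U,2U]$ contains at least $U/(3\log2U)$ primes. As $U\ge96^{10}$, at least half of them are good.

If $u$ is good, a reduced basis of $\Lambda_u$ satisfies $H<|e_1|\le|e_2|$ and $|e_1||e_2|\le2u/\sqrt3$. It gives a tiling of the plane by parallelograms of area $u$ and diameter less than $3u/H$. Every tile meeting the central square of side $6u/H$ in $uI_g\times uI_{g'}$ lies inside this rectangle. There are at least $36u/H^2$ such tiles, and each contributes its own lattice point.
\end{proof}

\subsection{The graph}
We define a bipartite graph $\mathcal G$. Its left and right vertex sets are two copies of the set of roots with $v_0\le2U/R$, so it has at most $V:=\lfloor4U^2/R^2\rfloor$ vertices. Its edges are the triples $e=(u,v,v')$ such that $u$ is a good prime and
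\[(v,v')\in\Lambda_u\cap(uI_g\times uI_{g'})\quad\text{for some }g,g'\in W.\]
By Claim~\ref{c:cone}, the edge determines $g$ and $g'$. It joins the left vertex $(u,v)\hat g^{-1}$ to the right vertex $(u,v')(\hat g')^{-1}$.

By Claim~\ref{c:good}, the number of edges divided by $V$ is at least
\[\frac{U}{6\log2U}\cdot(\#W)^2\cdot\frac{36U}{H^2}\cdot\frac{R^2}{4U^2}\ge\frac{c\cdot16^j}{(Mj)^3}\]
for some absolute $c>0$. We have $M^3\le64e^{3j/2}$ and $16e^{-3/2}>3$. So if $j_0$ is large enough, then
\begin{equation}\label{e:dense}
\mathcal G\text{ has at least }(5\cdot3^j+1)V\text{ edges.}
\end{equation}

Attach the vector $(u_0,sv_0)$ to a left vertex $(u_0,v_0)$, and the vector $(u_0,qv_0)$ to a right vertex $(u_0,v_0)$. Label the edge $e$, oriented from left to right, by
\[w_e=g(x,y^r)\cdot y^{m}\cdot g'(x^r,y)^{-1},\qquad m=(v'-rv)/u.\]
The integer $m$ is nonzero because $v'<u<r\le rv$. Reading labels along closed paths at a vertex $p$ defines a homomorphism $\Phi\colon\pi_1(\mathcal G,p)\to F$.

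\begin{claim}\label{c:inj}
The homomorphism $\Phi$ is injective, and the image of $\rho\circ\Phi$ fixes the vector attached to $p$.
\end{claim}
\begin{proof}
On vectors written as $(u,sv)$, the matrices $b_q^{rn}$ and $a^m$ act by \eqref{e:moves}. The same holds for $b_q^n$ and $a^{rm}$ on vectors written as $(u,qv)$. The middle syllable of $w_e$ sends $(u,sv)$ to $(u,qv')$. Hence $\rho(w_e)$ carries the vector at the left end of $e$ to the vector at its right end. This proves the second assertion.

An edge is determined by its left end and $g$: these give $(u,v)$, and then $v'$ is the residue of $rv$ modulo $u$. Likewise, an edge is determined by its right end and $g'$, since $u\nmid r$.

Now consider the label of a nonempty reduced path. Between two consecutive middle syllables there stands a word $g_1^{-1}g_2$ with distinct $g_1,g_2\in W$, evaluated at $(x,y^r)$ or at $(x^r,y)$. Both $g_1$ and $g_2$ have exactly $2j$ syllables and end with a power of $x$. So the reduced form of $g_1^{-1}g_2$ is nontrivial, and begins and ends with powers of $x$. The first and last middle syllables are also flanked by powers of $x$. Thus no middle syllable cancels, and the label is nontrivial.
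\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}~(\ref{p:large})]
Let $k$ be the least integer with $3^{jk}>V$. Since $\log V=O(Mj)$, we have $k=O(M)$. By \eqref{e:dense} and Lemma~\ref{l:graph}, there are noncommuting loops $\gamma_1,\gamma_2$ of length at most $2k$ at some vertex. The stabilizer of a nonzero vector in $\SL_2(\bQ)$ is abelian. So Claim~\ref{c:inj} shows that $\Phi([\gamma_1,\gamma_2])$ is a nontrivial element of $\ker\rho$. It has at most $8k(4j+1)$ syllables, and Lemma~\ref{l:basic} gives $\ell(q)=O(Mj)$.
\end{proof}

\section{General denominators}
We deduce Theorem~\ref{t:main}~(\ref{p:all}) from a bound that depends mildly on $r$.

\begin{thm}\label{t:general}
If $q=s/r\in(0,4)$ is in lowest terms, then
\[\ell(q)\le e^{O(\sqrt s)}(\log2r)^3.\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{t:main}~(\ref{p:all}) from Theorem~\ref{t:general}]
We may assume that $s/r$ is in lowest terms. Either Theorem~\ref{t:main}~(\ref{p:large}) applies, or $\log2r=O(\sqrt s\log2s)$ and Theorem~\ref{t:general} gives $\ell(q)\le e^{O(\sqrt s)}$. It remains to enlarge $C$.
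\end{proof}

The rest of this section proves Theorem~\ref{t:general}. By Lemma~\ref{l:basic}, we may assume that $s,r\ge2$. Put
\[\lambda=\lceil\log r\rceil,\qquad\theta=\log(4/q).\]
Since $4r\ge s+1$, we have $1-q/4\ge1/(s+1)$ and $\theta\ge1/(2s)$.

Give weight $\lambda$ to each syllable $y^m$ with $r\nmid m$, and weight $1$ to all other syllables. The \emph{weight} $|w|$ of $w\in F$ is the sum of the weights of its syllables. Then $|w^{-1}|=|w|$ and $|ww'|\le|w|+|w'|$.

Let $F$ act on the hyperbolic upper half plane through $\rho$, and let $o=\sqrt{-1}$, so that $d(o,wo)=2\log\|\rho(w)\|$. For integers $k\ge0$, define
\[N(k)=\#\{w\in F\mid |w|\le k\text{ and }d(o,wo)\le1\}.\]

\subsection{Upper and lower bounds for $N(k)$}

\begin{lem}\label{l:upper}
If $k<\ell(q)$, then $N(k)\le e^{11k}$.
\end{lem}
\begin{proof}
We have $N(0)=1$, so let $k\ge1$. By Lemma~\ref{l:basic}, the map $\rho$ is injective on words of weight at most $k$. For a word counted by $N(k)$, the entries of $\rho(w)$ lie in $[-2,2]$ and have the common denominator $r^{\lfloor k/\lambda\rfloor}\le e^k$. There are at most $(5e^k)^4\le e^{11k}$ such matrices.
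\end{proof}

\begin{lem}\label{l:seed}
If $t\ge2s$ is an integer with $2t<\ell(q)$, then $N(9\lambda t)\ge e^{2\theta t}/10$.
\end{lem}
\begin{proof}
Write $q=4\cos^2\phi$ with $0<\phi<\pi/2$, so that $\phi\ge\sin\phi\ge(s+1)^{-1/2}$. The first coordinates $\xi_n$ of $(1,0)(b_qa^{-1})^n$ satisfy $\xi_0=1$, $\xi_1=1-q$ and $\xi_{n+1}=(2-q)\xi_n-\xi_{n-1}$. Hence
\[\xi_n=(-1)^n\sin((2n+1)\phi)/\sin\phi.\]
Take $n=\lfloor\pi/(2\phi)\rfloor\le2s$. Then $|(2n+1)\phi-\pi|\le\phi$. Equality would make $q$ an algebraic integer, contrary to $r\ge2$. So $|\xi_n|<1$.

Starting from this vector, perform the following pair of moves $t$ times, allowing zero exponents. Given $(\xi,\eta)$, apply a power of $b_q$ to obtain $(\xi,\eta')$ with $|\eta'|\le q|\xi|/2$. Then apply a power of $a$ to obtain $(\xi',\eta')$ with $|\xi'|\le|\eta'|/2\le e^{-\theta}|\xi|$.

These moves are possible provided that $\xi$ and $\eta'$ are nonzero. We have $\xi\ne0$ because $\xi$ is congruent to $1$ modulo the proper ideal $s\bZ[1/r]$ of $\bZ[1/r]$. If $\eta'=0$, then the word used so far has at most $4t$ syllables and lower triangular image, and it is not a power of $x$ because $|\xi|<1$. By Lemma~\ref{l:basic}, this contradicts $2t<\ell(q)$.

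We obtain a word $g$ with at most $4t$ syllables such that $(1,0)\rho(g)=(\xi,\eta)$ satisfies $\xi^2+\eta^2\le5e^{-2\theta t}$. The words $g^{-1}x^mg$ are distinct and have weight at most $9\lambda t$. Moreover,
\[\rho(g^{-1}x^mg)=I+m\begin{pmatrix}-\eta\\ \xi\end{pmatrix}\begin{pmatrix}\xi&\eta\end{pmatrix}\]
has norm at most $3/2<e^{1/2}$ whenever $|m|\le e^{2\theta t}/10$.
\end{proof}

\subsection{A doubling inequality}
The next lemma is the main step of the proof.

\begin{lem}\label{l:double}
There is an absolute constant $C_1\ge1$ with the following property. Let $j,k,\kappa,R$ be positive integers, and let $W\subset P_j$ be a finite set of words $g$ with $|g|\le\kappa$ and $\|\rho(g)\|\le2R$. If $C_1kR^2\le N(k)<\infty$, then
\[\left(N(k)\,\frac{\#W}{R}\right)^2\le C_1k^2\sum_{i=0}^kN(2i+2\lambda)\,N(2k-2i+2\kappa).\]
\end{lem}
\begin{proof}
Among the nontrivial words counted by $N(k)$, choose a set $S$ of at least $N(k)/(4k)$ words that have the same number of syllables and begin with powers of the same generator. They also end with powers of the same generator. After replacing $W$ by $W^{-1}$ if necessary, the words of $W$ begin with a power of the other generator.

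The points $wgo$, for $w\in S$ and $g\in W$, lie in a disc of radius $1+2\log2R$. This disc can be partitioned into at most $c_0R^2$ sets of diameter at most $1$, where $c_0$ is absolute. By the Cauchy--Schwarz inequality, at least $(\#S\,\#W)^2/(c_0R^2)$ quadruples $(w,g,w',g')\in(S\times W)^2$ satisfy
\[d(wgo,w'g'o)\le1.\]
At most $\#S(\#W)^2$ of them have $w=w'$. If $C_1\ge8c_0$, then $\#S\ge2c_0R^2$, and the number of such quadruples with $w\ne w'$ is at least
\begin{equation}\label{e:quad}
\frac{(\#S\,\#W)^2}{2c_0R^2}\ge\frac1{32c_0k^2}\left(N(k)\,\frac{\#W}{R}\right)^2.
\end{equation}

We now bound this number from above. Split $w$ and $w'$ at the first syllable where they differ:
\[w=p\,t^mv,\qquad w'=p\,t^{m'}v',\qquad t\in\{x,y\},\quad m\ne m'.\]
Put $i=|p|$ and
\[z=(wg)^{-1}w'g'=g^{-1}v^{-1}\,t^{m'-m}\,v'g'.\]
No syllables merge in the last expression, and $t^{m'-m}$ is its middle syllable. Hence $z$ determines $g,g',v,v'$ and $m'-m$. We have $d(o,zo)\le1$ and $|z|\le2k-2i+2\kappa$. So for a given $i$, there are at most $N(2k-2i+2\kappa)$ possibilities for $z$.

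Given $i$ and $z$, the quadruple is determined by $f=pt^m$. This word has weight at most $i+\lambda$, and $d(f^{-1}o,vo)=d(o,wo)\le1$. Partition the disc of radius $1$ about $vo$ into at most $c_0$ sets of diameter at most $1$. If $f_0^{-1}o$ and $f^{-1}o$ lie in the same set, then $f_0f^{-1}$ is counted by $N(2i+2\lambda)$. Fixing one $f_0$ for each set, we see that there are at most $c_0N(2i+2\lambda)$ possibilities for $f$. Summing over $i$ and comparing with \eqref{e:quad} proves the lemma.
\end{proof}

\subsection{Raising the growth rate}

\begin{proof}[Proof of Theorem~\ref{t:general}]
Let $B=C_2s^2\lambda^2$, where $C_2$ is a large absolute integer, and let $n_0=9\lambda B$. We may assume $n_0<\ell(q)$. For $n_0\le n<\ell(q)$, define
\[h(n)=\max_{0\le k\le n}\frac{\log N(k)}{k+B}.\]
This function is nondecreasing. By Lemma~\ref{l:upper}, and by Lemma~\ref{l:seed} with $t=B$,
\begin{equation}\label{e:range}
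11\ge h(n)\ge\frac{2\theta B-\log10}{10\lambda B}\ge\frac{\theta}{10\lambda}\ge\frac1{20s\lambda}.
\end{equation}

\begin{claim*}
Suppose $n\ge n_0$ and $3n<\ell(q)$. Then
\[h(3n)\ge\left(1+\frac1{32M}\right)h(n)\]
in each of the following cases:
\begin{enumerate}
\item[(A)] $M=2e^{12}\sqrt s$;
\item[(B)] $M=2e^{12}s^{1/4}$, provided that $r\le s^2$ and $h(n)\le1/4$.
\end{enumerate}
\end{claim*}

To prove the claim, write $h=h(n)$ and $h'=h(3n)$. Put $(\tau,\omega)=(s,2)$ in case (A), and $(\tau,\omega)=(q,1+\lambda)$ in case (B). Then $h\omega\le22$ in case (A), and $h\omega\le(1+\log s)/2$ in case (B). In both cases,
\[M^2/(4\tau)\ge e^{h\omega+2},\qquad h\omega\le M,\qquad4(1+\tau)\le e^M.\]

Choose $k\le n$ attaining the maximum in $h(n)$, and note that $k\ge1$. Set
\[K=k+B,\qquad j=\left\lfloor\frac{hK}{12M}\right\rfloor,\qquad\kappa=\omega j\le K/12.\]
Thus $N(k)=e^{hK}$. By \eqref{e:range}, we have $j+1\ge cK/(s^{3/2}\lambda)$ for some absolute $c>0$. The ratio $K/(\lambda+\log K)$ increases with $K$, and $\lambda+\log B\le(7+\log C_2)\sqrt s\,\lambda$. Therefore
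\[j+1\ge\frac{c\,C_2}{7+\log C_2}\,(\lambda+\log K).\]
We fix $C_2$ so large that this implies
\begin{equation}\label{e:j}
j\ge22\lambda+\log(25C_1K^5).
\end{equation}

Apply Lemma~\ref{l:words} to
\[\nu(g)=\|g(a,b_\tau)\|\le\prod_i(1+\tau n_i)(1+m_i).\]
In case (A), replace each resulting word $g$ by $g(x,y^r)$. In both cases we obtain a set $W\subset P_j$ of words with $|g|\le\kappa$ and $\|\rho(g)\|\le2R$, where
\[R^2\le e^{6Mj}\le e^{hK/2},\qquad\frac{\#W}{R}\ge\frac{e^{h\kappa+2j}}{5K}.\]
Here we used $Mj\le hK/12\le K$. By \eqref{e:j}, we have $e^{hK/2}\ge e^j\ge C_1k$, so Lemma~\ref{l:double} applies.

Since $2k+2\kappa+2\lambda\le3n$, each term of the sum in that lemma is at most $e^{2h'(K+\kappa+\lambda)}$. There are at most $K$ terms, so
\[e^{2h(K+\kappa)+4j}\le25C_1K^5\,e^{2h'(K+\kappa+\lambda)}.\]
Using \eqref{e:j} and $h\le11$, we get
\[2(h'-h)(K+\kappa+\lambda)\ge4j-2h\lambda-\log(25C_1K^5)\ge3j.\]
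As $K+\kappa+\lambda\le2K$ and $j\ge hK/(24M)$, it follows that $h'-h\ge h/(32M)$. This proves the claim.

We now start at $n_0$ and triple $n$ repeatedly, for as long as it stays below $\ell(q)$. If $r>s^2$, then $\theta\ge\lambda/2$, so $h(n_0)\ge1/20$ by \eqref{e:range}. If $r\le s^2$, then by \eqref{e:range} and case (B), we reach $h(n)>1/4$ within
\[O\left(s^{1/4}\log(20s\lambda)\right)=O(\sqrt s)\]
steps. In either situation, case (A) shows that $O(\sqrt s)$ further steps would give $h(n)>11$, contrary to \eqref{e:range}. So the process stops after $O(\sqrt s)$ steps, and
\[\ell(q)\le3^{O(\sqrt s)}n_0\le e^{O(\sqrt s)}\lambda^3.\qedhere\]
\end{proof}

\section{On $2$--step relation numbers}
We finish with Theorem~\ref{t:two}. Note that a sum of two signed unit fractions is a three--term fraction, and that dividing a three--term fraction by a nonzero integer gives another one.

\subsection{Unit fractions}

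\begin{lem}\label{l:unit}
Let $p$ be a prime, and let $q=s/p$.
\begin{enumerate}
\item If $q$ is a three--term fraction, then $\ell(q)\le2$.
\item The converse holds if $p\nmid s$ and $p^2\not\equiv\pm1\pmod s$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $q=1/z_1+1/z_2+1/z_3$, where $z_3$ has the largest $p$--adic valuation. At any other prime, the largest of the three valuations is attained at least twice, since $q$ is integral there. So at each prime where $z_1$ and $z_2$ have different valuations, both are at most that of $z_3$. With $d=\gcd(z_1,z_2)$, the numbers
\[m_2=z_1/d,\quad m_4=z_2/d,\quad m_1=-z_3/m_2,\quad m_5=-z_3/m_4\]
are therefore nonzero integers. Put $\xi=1-qz_3$. Then $m_1+m_5=d\xi$, and
\[(1,0)\mb{m_1}(1,qm_1)\ma{m_2}(\xi,qm_1)\mb{-d}(\xi,-qm_5)\ma{m_4}(1,-qm_5)\mb{m_5}(1,0).\]

(2) Let $w=y^{m_1}\cdots y^{m_{2k+1}}$, with $k\in\{1,2\}$, have lower triangular image. Its diagonal entries $\alpha,\alpha^{-1}$ are integer polynomials in $q$ of degree at most two with constant term $1$. Hence $\alpha=\pm p^i$ with $|i|\le2$, and $\alpha\equiv1\pmod s$. The hypothesis implies $s\ge3$ and $p\not\equiv\pm1\pmod s$, so $\alpha=1$.

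This excludes $k=1$, where $\alpha=1+qm_1m_2$. So $k=2$ and $\rho(w)$ fixes $(1,0)$. Following this vector forwards through three syllables and backwards through two, we obtain
\[m_1m_2=m_4m_5=:n,\qquad m_1+m_3(1+qn)+m_5=0.\]
Dividing by $m_3n$ gives $-q=1/n+1/(m_2m_3)+1/(m_3m_4)$.
\end{proof}

Let $E_s'$ be the set of $r\ge1$ for which $s/r$ is not a three--term fraction.

\begin{lem}\label{l:primes}
Each of the sets $E_s$ and $E_s'$ is closed under taking positive divisors, and is finite if it contains only finitely many primes.
\end{lem}
\begin{proof}
The first assertion follows from Lemma~\ref{l:basic} and the remark opening this section. For the second, it suffices to show that every prime $p$ has a power outside both sets. Write $s=p^is'$ with $p\nmid s'$, and choose $f\ge1$ with $p^f=1+s'n$ for some integer $n$. Then
\[\frac{s}{p^{i+f}}=\frac{s'}{p^f}=\frac1n-\frac1{np^f}.\]
Also $\ell(s'/p^f)\le2$, by Lemma~\ref{l:divisor} with $(h,h',d)=(1,0,p^f)$.
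\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:two}]
By Lemma~\ref{l:unit}, every prime in $E_s$ lies in $E_s'$. So by Lemma~\ref{l:primes}, the set $E_s$ is finite whenever $E_s'$ is. This gives one direction of part~(\ref{p:equiv}), and part~(\ref{p:35}) follows from the theorem of Stewart and Webb.

For part~(\ref{p:density}), put $f(n)=\exp(c'(\log n)^{2/3})$, so that $f(mn)\le f(m)f(n)$. If $c'>0$ is small enough in terms of $s$, then $f(p)<p$ for all primes $p$, and Vaughan's theorem shows that the sum of $f(p)/p$ over the primes $p\in E_s$ converges. All prime factors of an element of $E_s$ lie in $E_s$. Hence
\[\sum_{r\in E_s}\frac{f(r)}r\le\prod_{p\in E_s\text{ prime}}\left(1-\frac{f(p)}p\right)^{-1}<\infty.\]
It follows that $\#(E_s\cap[1,N])\le\sqrt N+O_s(N/f(\sqrt N))$, as required.

Finally, suppose that all the sets $E_s$ are finite. Fix $s$, and choose a prime $t\equiv-1\pmod{4s}$. Write $t=sn-1$. Let $p$ be a prime so large that $p>st$ and $\ell(st/p)\le2$. If $p=tm+\epsilon$ with $\epsilon=\pm1$, then
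\[\frac sp=\frac1{mn}-\frac{\epsilon}{mnp}+\frac1{np}.\]
Otherwise $p^2\not\equiv\pm1\pmod t$, because $-1$ is not a square modulo $t$. Then $st/p$ is a three--term fraction by Lemma~\ref{l:unit}, and hence so is $s/p$. Thus $E_s'$ contains only finitely many primes, and it is finite by Lemma~\ref{l:primes}.
\end{proof}

\subsection{The case $s=24$}
Since this numerator was left open in~\cite{KK}, we include a direct proof of the case of~\cite{SW} that it needs. Every prime $p>200$ can be written as $p=24k+t$ with $k\ge6$, where either $|t|\in\{1,5,7\}$, or $|t|\in\{11,13\}$ and $k$ is even. We have
\[\frac{24}p=\frac1k-\frac t{kp},\]
so we may assume $|t|>1$. Then $t$ is prime to $kp$. The number $kp$ has at least four positive divisors, and at least eight if $k$ is even. In each case this exceeds $(|t|-1)/2$, so two distinct positive divisors satisfy $d_1\pm d_2=tm$ for some integer $m\ne0$. Now
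\[\frac t{kp}=\frac{d_1}{mkp}\pm\frac{d_2}{mkp}\]
is a sum of two signed unit fractions. By Lemmata~\ref{l:unit} and~\ref{l:primes}, the set $E_{24}$ is finite.

\end{document}
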